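\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Complete computable conditions]{Complete computable conditions for stochastic dynamics in families of unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give finitely checkable conditions on a parameter interval, in a family of S-unimodal maps, which yield an explicit upper bound for the measure of its non-stochastic parameters. For the quadratic family $x^2-a$ the conditions are complete: they hold near almost every stochastic parameter, and the resulting bound has the optimal exponent. It follows that the measure of the set of stochastic parameters is a computable real number. A short calculation shows that this number exceeds $10^{-2}$; the bound of Luzzatto and Takahasi was $10^{-5000}$. We also show that the non-stochastic parameters in $[2-\eps,2]$ have measure of exact order $\eps^2$.
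\end{abstract}

\maketitle

\section{Introduction}

Let $\{f_a\}$ be a family of unimodal interval maps. A parameter is \emph{regular} if $f_a$ has a hyperbolic attracting cycle. It is \emph{stochastic} if $f_a$ has an ergodic absolutely continuous invariant probability measure with positive Lyapunov exponent. We write $\Omega^-$ and $\Omega^+$ for these two sets, which are disjoint for the maps studied here \cite{MS}. In the quadratic family $f_a(x)=x^2-a$, $-1/4\le a\le 2$, the set $\Omega^-$ is open and dense \cite{GSw,Ly1}, the set $\Omega^+$ has positive measure \cite{J1,BC}, and their union has full measure \cite{Ly2}. Tsujii \cite{Ts1} and Gao and Shen \cite{GS} showed that very general expanding parameters are density points of $\Omega^+$. None of these results says how large $\Omega^+$ is, and membership of $\Omega^+$ is undecidable \cite{ArM}.

Quantitative versions of Jakobson's theorem were developed by Jakobson \cite{J2} and by Luzzatto and Takahasi \cite{LT}. The latter gave computable sufficient conditions for a parameter interval to contain a definite proportion of stochastic parameters. They verified them on $[2-10^{-4990},2]$ and obtained $|\Omega^+|>10^{-5000}$. Huang's thesis \cite{Hu} treats an interval away from the Chebyshev parameter, with a bound which is, to our knowledge, of order $10^{-16}$. Shishikura has announced an effective approach through Yoccoz puzzles, from which we know of no published bound. The computations of \cite{GKLP,PPL} prepare a large-scale application of \cite{LT}. They suggest that $|\Omega^+|$ is about $0.54$, in agreement with the lower bound for $|\Omega^-|$ in \cite{TW}, but they do not bound $|\Omega^+|$ from below.

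The best one can ask of computable conditions is that they lose nothing, so that the lower bounds they produce converge to the true measure. We give conditions with this property. They are also efficient enough to prove $|\Omega^+|>10^{-2}$ with a pocket calculator. Two limitations should be stated. We assume negative Schwarzian derivative, whereas \cite{LT} allows $C^2$ maps. Also, we have not run the algorithm that computes $|\Omega^+|$, and we have no bound on its running time, so the value $0.54$ remains unproved.

We exclude a parameter when the derivative along its critical orbit first falls below a threshold. The parameters excluded at time $n$ with a given itinerary form a set whose diameter is governed by the inverse \emph{square} of a derivative. A renewal inequality bounds the sum of these inverse squares over all itineraries. No partition of parameter space and no bounded distortion in the parameter are needed.

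Binding periods come from Benedicks and Carleson \cite{BC}. The use of the weight $|f'|^{-2}$, acting on simple poles along the critical orbit, is borrowed from the transfer operator in the transversality results of Levin \cite{Le} and Tsujii \cite{Ts2}. Related decompositions are used to bound Poincar\'e series of a single map in \cite{GrS,AL}.

Section~\ref{s:results} states the results and Section~\ref{s:explicit} gives the explicit estimates. Sections~\ref{s:setup}--\ref{s:measure} prove the Main Theorem, and Section~\ref{s:complete} proves completeness.

\section{Statement of results}\label{s:results}

Let $I$ be a compact interval with $0$ in its interior. Let $f:I\to\mathbb R$ be $C^3$, with $f'(0)=0<f''(0)$, and with nonzero derivative and negative Schwarzian derivative away from $0$. Fix $L,M>0$ with
\[
|f'(x)|\ge L|x|,\qquad |f''(x)|\le M\qquad(x\in I).
\]
As in \cite{LT} we consider $f_a=f-a$. Put
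\[
c_n=c_n(a)=f_a^n(0),\qquad d_n=d_n(a)=|(f_a^n)'(c_1)|=\prod_{j=1}^n|f'(c_j)|,\qquad d_0=1.
\]
For each parameter considered we assume the following. There is a compact interval $I_a\subset I$ containing $0$, with $f_a(I_a)\subset I_a$ and $f_a(\partial I_a)\subset\partial I_a$, whose fixed endpoint is repelling. Moreover $c_1<0<c_2$, and $X_a=[c_1,c_2]$ is forward invariant. For $f(x)=x^2$ this holds when $1<a\le2$, with $I=[-2,2]$, $L=M=2$ and $I_a=[-\beta,\beta]$, where $\beta=(1+\sqrt{1+4a})/2$.

A \emph{word} $\sigma$ is a finite sequence of signs, and $|\sigma|$ is its length. We give $0$ the sign $+$ and write $\sigma_n$ for the sign of $c_n$.

We use two standard facts. Let $h=f_a^i$ have no critical point in the interior of a compact interval $V$, and let $x,y\in V$.
\begin{itemize}
\item[(S1)] $(h(x)-h(y))^2\ge h'(x)h'(y)(x-y)^2$.
\item[(S2)] If $h(V)$ has centre $h(x)$ and radius $r$, then $|h'(x)|\ge r/|V|$ and $|h'(y)|\le4|h'(x)|$.
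\end{itemize}
Both follow from the concavity of $|(h^{-1})'|^{-1/2}$.

For two parameters $a,b$, let $s_j$ be the difference quotient of $f$ between $c_j(a)$ and $c_j(b)$, or the derivative if these points coincide. Put $\bar d_j=s_1\cdots s_j$ and $\bar d_0=1$. We have $c_{j+1}(a)-c_{j+1}(b)=s_j(c_j(a)-c_j(b))+b-a$. If $c_j(a)c_j(b)>0$ for $1\le j<n$, this recursion and (S1) give
\begin{equation}\label{secant}
c_n(a)-c_n(b)=(b-a)\,\bar d_{n-1}\sum_{j=0}^{n-1}\frac1{\bar d_j},
\qquad |\bar d_j|\ge\sqrt{d_j(a)d_j(b)}\quad(j<n).
\end{equation}

\subsection{Computable starting conditions}
Fix a compact parameter interval $\Omega$, integers $1\le J\le N$, and numbers $\delta\in(0,\infty]$, $k>0$, $\lambda\ge0$. Set
\[
\Delta=(-\delta,\delta),\qquad K_n=kn^2e^{\lambda n},\qquad \phi_i=K_{N+i}/K_N .
\]
Note that $K_{m+i}\le\phi_iK_m$ for $m\ge N$. The following are required for all $a,b\in\Omega$.

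\smallskip
\textbf{(A1) Initial expansion.} $d_j\ge D_j>0$ for $1\le j\le N$, and $D_N\ge K_N$.

\smallskip
In particular $\sigma_1,\dots,\sigma_N$ are constant on $\Omega$. Let $P=\sigma_1\dots\sigma_{J-1}$. Choose an integer $G\ge1$ such that two occurrences of $P$ in a word always start at least $G$ places apart. The choice $G=1$ is always allowed.

\smallskip
\textbf{(A2) Non-resonance.} $\bigl|\sum_{j=0}^N1/\bar d_j\bigr|\ge T_0$.

\smallskip
By \eqref{secant} one may always take $T_0=1-\sum_{j=1}^N1/D_j$.

\smallskip
\textbf{(A3) Binding.} If $x\in\Delta\cap X_a$, then for $1\le j<J$ the point $f_a^j(x)$ lies outside $\Delta$ and has sign $\sigma_j$, and
\[
d_{J-1}\,|f_a^J(x)-c_J|\le\rho\,|(f_a^J)'(x)|^2 .
\]

\textbf{(A4) Expansion outside $\Delta$.} There are numbers $g(\tau)\ge0$, indexed by nonempty words, and $\ell_i\ge0$ with $\ell_0=1$, such that:
\begin{itemize}
\item[(a)] if $x\in X_a$ first enters $\Delta$ at time $i\ge0$, and $\tau$ is the word of signs of $x,\dots,f_a^i(x)$, then $|(f_a^i)'(x)|^{-2}\le g(\tau)$;
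\item[(b)] if $x\in\Delta\cap X_a$ and $f_a(x),\dots,f_a^i(x)\notin\Delta$, then $|(f_a^i)'(f_a(x))|^{-1}\le\ell_i$;
\item[(c)] if $c_{N+1},\dots,c_{N+i}\notin\Delta$, then $K_N/d_{N+i}\le\ell_i$;
\item[(d)] $\sum_i\phi_i\ell_i\le\Lambda<\infty$, and $\sum\phi_{|\tau|-1}g(\tau)\le\Gamma<\infty$, where the last sum is over the words with a given first letter, for either choice of that letter.
\end{itemize}

Condition (A4) can be certified in finitely many steps. Let
\[
H_i=\sum_{|\tau|=i}\sup|(f_a^i)'(x)|^{-2},
\]
where the supremum is over $a\in\Omega$ and those $x\in X_a$ for which $x,\dots,f_a^{i-1}(x)$ lie outside $\Delta$ and have signs $\tau$. An empty supremum is $0$. Define $H_i^0$ in the same way, with the extra restriction $|f_a^i(x)|\le\delta$. Then
\begin{equation}\label{sub}
H_{i+l}\le H_iH_l,\qquad H^0_{i+l}\le H_iH^0_l,
\end{equation}
and (A4) holds with $\Gamma=2\sum\phi_iH_i^0$ and $\Lambda=\sum\phi_iH_i^{1/2}$. If $H_{i_0}<e^{-2\lambda i_0}$ for some $i_0$, then \eqref{sub} bounds both series explicitly in terms of the $H_i$ and $H_i^0$ with $i\le i_0$.

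\subsection{Conditions on the constants}
For $N<m\le\infty$ put
\[
E_m=\frac{4(\Lambda-1)}{kN^2}+\frac\Lambda k\sum_{t}\Bigl(\frac1t+\frac1m\Bigr)^2,
\]
where $t$ runs over the integers $N+1,\,N+1+G,\,N+1+2G,\dots$ not exceeding $m$. For finite $m$ put
\[
W_m=E_m+\sum_{j=J}^N\frac{K_{m+j}}{K_mD_j}.
\]
Simple bounds which do not involve $m$ are
\begin{equation}\label{crude}
E_m\le\frac{4\Lambda}{kN^2}\Bigl(2+\frac NG\Bigr),\qquad W_m\le E_m+\sum_{j=J}^N\frac{\phi_j}{D_j}.
\end{equation}
Let $\delta_*=\min\{\delta,\Lambda\phi_1/L\}$. We require three conditions.
\begin{itemize}
\item[\textbf{(C1)}] $T:=T_0-E_\infty>0$.
\item[\textbf{(C2)}] $R:=\frac52M\rho\,\Gamma\sup_mW_m<1$.
\item[\textbf{(C3)}] $kN^2\ge40\Lambda^2$, and $[-\frac52\delta_*,\frac52\delta_*]\subset I_a$ for $a\in\Omega$. For each $1\le j\le N$, either $|c_j|\ge\frac52\delta_*$ on $\Omega$, or $D_j\ge10\Lambda\phi_j$.
\end{itemize}

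\subsection{The main result}
Define
\[
\Omega^*=\{a\in\Omega:\ d_n(a)\ge K_n/\Lambda\ \text{ for all }n\ge N\}.
\]
An S-unimodal map with a non-flat critical point and $d_n\to\infty$ has an absolutely continuous invariant probability measure \cite{BSS}. This measure is ergodic and has positive exponent \cite{Ke,MS}. Hence $\Omega^*\subset\Omega^+$. If $\lambda>0$, the maps in $\Omega^*$ satisfy the Collet--Eckmann condition.

\begin{maintheorem}
If (A1)--(A4) and (C1)--(C3) hold, then
\[
|\Omega\setminus\Omega^*|\le\eta:=\frac{20\,\Gamma K_{N+1}}{9\,LT(1-R)\,D_N^2}.
\]
\end{maintheorem}

The next two theorems show that the conditions are complete and that $\eta$ has the correct exponent.

\begin{theorem}\label{t:local}
Let $a_0$ be an interior parameter of the family, with $c_1\notin\partial I_{a_0}$, at which
\begin{equation}\label{typical}
\liminf_{n\to\infty}\frac{\log d_n}n>0,\qquad
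\lim_{n\to\infty}\frac{\log|c_n|}n=0,\qquad
\sum_{j\ge0}\frac1{(f_{a_0}^j)'(c_1)}\ne0 .
\end{equation}
Then for each $\zeta>0$, every sufficiently short interval $\Omega\ni a_0$ satisfies (A1)--(A4) and (C1)--(C3) with suitable constants, and
\[
|\Omega|^{2+\zeta}\le|\Omega\setminus\Omega^+|\le\eta\le|\Omega|^{2-\zeta}.
\]
\end{theorem}

\begin{theorem}\label{t:computable}
In the quadratic family, let $A\subset[1,2]$ be an interval with rational endpoints. Then
\[
|\Omega^+\cap A|=\sup\sum_i(|\omega_i|-\eta_i).
\]
The supremum is over finite families of disjoint intervals $\omega_i\subset A$ which satisfy the hypotheses of the Main Theorem, with bounds $\eta_i$. There is an algorithm which, given $A$ and $n$, computes $|\Omega^+\cap A|$ to within $2^{-n}$.
\end{theorem}

There are no stochastic parameters $a\le1$, so $|\Omega^+|$ is a computable real number.

\section{Explicit estimates for the quadratic family}\label{s:explicit}

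In this section $f_a(x)=x^2-a$, and we assume the Main Theorem.

\begin{theorem}\label{t:number}
$|\Omega^+|>0.011$.
\end{theorem}

\begin{theorem}\label{t:cheb}
There is $C>0$ such that $C^{-1}\eps^2\le|[2-\eps,2]\setminus\Omega^+|\le C\eps^2$ for $0<\eps\le1$.
\end{theorem}

Put $\kappa=\beta-a$, so that $0\le\kappa\le\frac23(2-a)$. Since $\beta^2=\beta+a$, we have $\beta^2-f_a(x)^2=(\beta^2-x^2)(x^2+\kappa)$. For an orbit $x_l=f_a^l(x)$ which avoids $0$ before time $i$, it follows that
\begin{equation}\label{metric}
(\beta^2-x^2)\,|(f_a^i)'(x)|^2=(\beta^2-x_i^2)\prod_{l<i}\frac{4x_l^2}{x_l^2+\kappa}.
\end{equation}
This is a form of the Ulam--von Neumann change of coordinates, which is also used in \cite{LT}.

\subsection{A criterion involving only the first $N$ derivatives}

\begin{proposition}\label{simple}
Let $\omega\subset[1.9,2]$ be an interval and let $N\ge6$. Suppose that $d_j\ge D_j>0$ on $\omega$ for $1\le j\le N$, that $D_j\ge40$ for $j\ge3$, and that $D_N\ge10N$. Suppose also that for some $S<0.55$,
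\[
\sum_{j=1}^N\frac1{D_j}\le S,\qquad\sum_{j=1}^N\frac{(1+j/N)^2}{D_j}\le S+0.2 .
\]
Then
\[
|\omega\setminus\Omega^+|\le\eta:=\frac{80\,(N+1)^2}{9N\,(0.55-S)(0.9-S)\,D_N^2}.
\]
\end{proposition}

\begin{proof}
Take $\delta=\infty$, $J=G=1$, $\lambda=0$ and $k=10/N$. Then (A1)--(A4) hold with $T_0=1-S$, $\rho=1/4$ and $\Gamma=\Lambda=1$. Condition (C3) holds because $\frac52\delta_*=\frac54(1+1/N)^2<1.71\le|c_1|,|c_2|$ and $\phi_j\le4$ for $j\le N$.

Let $y=N/m$. Comparison with an integral gives $E_\infty\le0.1$ and
\[
10E_m\le1-2y\log y-y^2\le2.5-2y .
\]
For the last inequality, note that $1-2y\log y-y^2+2y$ is largest where $\log y=-y$. There $y<0.57$, and the value is $(1+y)^2<2.5$. By convexity in $y$ we also have $\sum_j(1+jy/N)^2/D_j\le S+0.2y$. Hence $W_m\le S+0.25$, so $1-R\ge\frac54(0.55-S)$ and $T\ge0.9-S$. Now apply the Main Theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{t:number}}
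We use the six disjoint intervals $\omega=[a_-,a_+]$ of Table~\ref{table}. Iterating at the two endpoints shows that, for $j\le N$, the numbers $c_j(a_\pm)$ have the same sign and modulus at least $m_j$, where $m_1=a_-$. It also shows that $|c_{N+1}(a_\pm)|\le\bar c$.

\begin{table}[ht]
\centering\footnotesize\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{c|c|ccccccc|c|rcc}
$\omega$&$N$&$m_2$&$m_3$&$m_4$&$m_5$&$m_6$&$m_7$&$m_8$&$\bar c$&$D_N$&$S$&$10^5\eta\le$\\\hline
$[1.9682,1.9709]$&8&1.905&1.663&0.797&1.182&0.195&1.643&0.730&1.437&915&0.378&120\\
$[1.9734,1.9762]$&8&1.920&1.716&0.972&0.830&0.919&0.319&0.699&1.536&1060&0.364&81\\
$[1.9781,1.9807]$&8&1.934&1.765&1.138&0.462&1.511&0.307&0.675&1.570&1130&0.363&71\\
$[1.9870,1.9904]$&7&1.961&1.859&1.469&0.172&1.655&0.749&&1.429&830&0.363&118\\
$[1.9929,1.9956]$&7&1.978&1.922&1.703&0.908&0.317&0.629&&1.597&1075&0.344&62\\
$[1.9970,1.9987]$&7&1.991&1.967&1.872&1.509&0.281&0.614&&1.682&1515&0.339&30
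\end{tabular}
\medskip
\caption{Data for Theorem~\ref{t:number}.}\label{table}
\end{table}

These bounds hold on all of $\omega$. Indeed, in each row $\sum_{j=1}^N\prod_{l\le j}(2m_l)^{-1}<0.4$. So if the bounds hold on $\omega$ before time $n\le N+1$, then \eqref{secant} shows that $c_n$ is injective on $\omega$. It is therefore monotone, and lies between its values at the endpoints.

For $j<N$ take $D_j=\prod_{l\le j}2m_l$. For $j=N$ apply \eqref{metric} at $x=c_1$, and use $\beta^2-a^2=\kappa\beta^2$ and $\beta^2\ge2a$. With $\bar\kappa=\frac23(2-a_-)$ we get
\[
d_N^2\ge\frac{4^N\,\bigl(1-\bar c^2/(2a_-)\bigr)}{\bar\kappa\,\prod_{j=1}^N(1+\bar\kappa/m_j^2)},
\]
which gives the listed $D_N$. In the order of the rows, the two sums in Proposition~\ref{simple} are at most
\[
0.378,\ 0.364,\ 0.363,\ 0.363,\ 0.344,\ 0.339
\quad\text{and}\quad
0.567,\ 0.530,\ 0.528,\ 0.558,\ 0.505,\ 0.49 .
\]
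Also $D_j>49$ for $j\ge3$. The proposition therefore applies and gives the last column. The intervals have total length $0.0159$ and the values of $\eta$ add up to at most $0.00482$. Thus $|\Omega^+|\ge0.01108$. \qed

\subsection{Proof of Theorem~\ref{t:cheb}}
The following lemma holds for any of our families.

\begin{lemma}\label{window}
Let $b\in\Omega$ satisfy $c_n(b)=0$, and let $r=1/(3D)$. Suppose that $|\partial_xf_a^n(x)|\le D|x|$ and $|\partial_af_a^n(x)|\le D$ for $a\in\Omega$ and $|x|\le r$. Then every $a\in\Omega$ with $|a-b|\le r^2$ is regular.
\end{lemma}

\begin{proof}
On $[-r,r]$ we have $|f_a^n|\le2Dr^2<r$ and $|(f_a^n)'|\le1/3$.
\end{proof}

It suffices to treat small $\eps$. Let $\Omega=[2-\eps,2]$, $\delta=2\sqrt\eps$ and $\lambda=0$. Let $J=N$ be the largest integer with $4^N\eps\le1/100$. Put $k=K/N^2$, where the large constant $K$ is chosen below.

For $x\in\Delta$, induction gives $2-|f_a^j(x)|\le5\cdot4^{j-1}\eps\le4^{j-N}/80$ for $1\le j\le N$, with signs $-+\dots+$. So any product of $j$ consecutive derivatives along these points lies in $[0.99\cdot4^j,4^j]$. Thus (A1)--(A3) hold with $D_j=0.99\cdot4^j$, $T_0=1/2$, $\rho=1$ and $G=N-1$.

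Outside $\Delta$ each factor in \eqref{metric} is at least $16/5$. Hence we may take $g(\tau)=2(5/16)^{|\tau|-1}$, and $\Gamma$ is an absolute constant.

Next let $x\in f_a(\Delta)$, so that $\beta^2-x^2\le20\eps$, and suppose that $x_0,\dots,x_{i-1}\notin\Delta$. If all these points have modulus at least $1$, then $|(f_a^i)'(x)|\ge2^i$. Otherwise let $l<i$ be the last index with $|x_l|<1$. By \eqref{metric} and $\beta^2\ge3$,
\[
|(f_a^i)'(x)|^2\ge\frac{(16/5)^l}{10\eps}\cdot16\eps\cdot4^{i-l-1}\ge\tfrac12(16/5)^i .
\]
So (A4)(b) holds with $\ell_i=2(3/5)^i$ for $i\ge1$. The case $x=c_1$ gives (A4)(c) as soon as $(5/3)^N\ge K$. Thus $\Lambda$ is also an absolute constant.

By \eqref{crude}, $E_m\le16\Lambda/K$ and $W_m\le16\Lambda/K+4/D_N$. For $K$ large and $\eps$ small, (C1)--(C3) therefore hold with $T\ge1/4$ and $R\le1/2$. Hence $\eta\le CD_N^{-2}\le C'\eps^2$.

For the lower bound let $a=2-\eps/2$. By \eqref{secant} with $b=2$, the number $2-c_N(a)$ exceeds a positive absolute constant. As long as $c_j\ge0$ we have $2-c_{j+1}\ge2(2-c_j)-\eps$. So $c_n(a)<0$ for some $n$ with $N<n\le N+C$. Since $c_n(2)=2$, there is $b\in\Omega$ with $c_n(b)=0$. Lemma~\ref{window} with $D=4^n\le C'/\eps$ finishes the proof. \qed

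\section{Setting up the exclusion}\label{s:setup}

In Sections~\ref{s:setup}--\ref{s:measure} we assume the hypotheses of the Main Theorem. A \emph{return} for $a\in\Omega$ is a time $n>N$ with $c_n\in\Delta$. By (A3), the signs after a return spell $P$. Hence returns are at least $G$ apart, and also at least $J$ apart. We say that $a$ \emph{fails at time $n$} if $n$ is its first return with $d_n<K_n$.

\begin{lemma}\label{growth}
Suppose that $a$ does not fail before time $n\le\infty$. For $N\le j<n$ let $t$ be the last return not exceeding $j$, or $t=N$ if there is none. Then
\[
\frac1{d_j}\le\frac{\ell_{j-t}}{K_t}\le\frac\Lambda{K_j},
\qquad\text{and}\qquad\sum_{N<j<n}\frac1{d_j}\le E_\infty .
\]
\end{lemma}

\begin{proof}
The first inequality is (A4)(b) or (c), and the second follows from $K_j\le\phi_{j-t}K_t$. The terms with $t=N$ contribute at most $(\Lambda-1)/K_N$ to the sum. Those belonging to a return $t$ contribute at most $\Lambda/K_t$. Returns are at least $G$ apart, so the total is at most $E_\infty$.
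\end{proof}

In particular, a parameter which never fails belongs to $\Omega^*$.

We need bounds for $1/d_j$ which depend only on the itinerary. For a word $\sigma$ of length $m>N$, let $O(\sigma)$ be the set of positions $t\in(N,m]$ which are immediately followed by $P$ in the concatenation $\sigma P$. Define
\[
w_j(\sigma)=\frac1{D_j}\quad(j\le N),\qquad
w_j(\sigma)=\sum_{\substack{t\in O(\sigma)\cup\{N\}\\ t\le j}}\frac{\ell_{j-t}}{K_t}\quad(N<j\le m).
\]

\begin{lemma}\label{weights}
For every word $\sigma$ of length $m>N$,
\[
\sum_{j=J}^mK_{m+j}\,w_j(\sigma)\le K_mW_m .
\]
If $m$ is a return for $a$, and $a$ does not fail up to and including time $m$, then $1/d_j\le w_j(\sigma_1\dots\sigma_m)$ for $1\le j\le m$.
\end{lemma}

\begin{proof}
We have $K_{m+j}\le\phi_{j-t}K_{m+t}$ and
\begin{equation}\label{ratio}
\frac{K_{m+t}}{K_mK_t}=\frac1k\Bigl(\frac1t+\frac1m\Bigr)^2 .
\end{equation}
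After division by $K_m$, the terms with $j>N$ and $t=N$ thus contribute at most $4(\Lambda-1)/(kN^2)$. Each $t\in O(\sigma)$ contributes at most $\Lambda$ times \eqref{ratio}. The elements of $O(\sigma)$ are at least $G$ apart, so the terms with $j>N$ contribute at most $E_m$. This proves the first claim.

If $m$ is a return, the itinerary of $a$ begins with $\sigma_1\dots\sigma_mP$. Hence $O(\sigma_1\dots\sigma_m)$ contains all returns up to $m$, and Lemma~\ref{growth} gives the second claim.
\end{proof}

\section{The binding period}\label{s:binding}

In this section $a$ is a parameter which fails at time $n$, and $m<n$ is one of its returns. By (A1) and Lemma~\ref{growth}, $c_j\ne0$ for $1\le j<n$. Write $A_j=|f'(c_j)|$, so that $A_j\le M|c_j|$.

The \emph{binding period} $p$ of $m$ is the least $j$ with $J\le j<n-m$ and
\[
|c_{m+j}-c_j|\ge A_j/M .
\]
If there is no such $j$, put $p=n-m$. In both cases $p\ge J$, and $\sigma_{m+j}=\sigma_j$ for $1\le j<p$.

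\begin{lemma}[Duration]\label{duration}
$p\le m$.
\end{lemma}

\begin{proof}
Suppose that $p>m$. Then $2m<n$ and $|c_{2m}-c_m|<A_m/M$, so $A_{2m}<2A_m$. The map $f_a^{m-1}$ has no critical point between $c_1$ and $c_{m+1}$. Since $|f''|\le M$, we have $|c_{m+1}-c_1|=|f(c_m)-f(0)|\ge A_m^2/(2M)$. By (S1),
\[
|c_{2m}-c_m|\ge\frac{A_m^2}{2M}\sqrt{d_{m-1}\frac{d_{2m-1}}{d_m}}
=\frac{A_m^2}{2M}\sqrt{\frac{d_{2m}}{A_mA_{2m}}}
>\frac{A_m}M\sqrt{\frac{d_{2m}}8}.
\]
But $d_{2m}\ge K_{2m}/\Lambda>8$ by Lemma~\ref{growth} and (C3). This is a contradiction.
\end{proof}

\begin{lemma}[Separation at the failure time]\label{separation}
If $p=n-m$, then $|c_n-c_p|\ge\frac35A_p/M$.
\end{lemma}

\begin{proof}
We have $d_n<K_n$ and $d_{n-1}\ge K_{n-1}/\Lambda$, so $A_n<\Lambda\phi_1$. Since $c_n\in\Delta$, it follows that $|c_n|<\delta_*$.

Suppose that the conclusion is false. Then $A_p<A_n+\frac35A_p$, and so $|c_n-c_p|<\frac32A_n/M$. Call $i\in[1,p]$ \emph{matched} if $\sigma_{n-i+l}=\sigma_l$ for $1\le l<i$. The index $p$ is matched. Choose a matched $i$ which minimises $r=|c_n-c_i|$. We have $r>0$, because $f_a^i$ is injective between $0$ and $c_{n-i}\neq0$. Also $r<\frac32A_n/M\le\frac32|c_n|$. Therefore
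\[
A_i<\tfrac52A_n,\qquad |c_i|<\tfrac52\delta_*,\qquad V_0:=(c_n-r,c_n+r)\subset I_a .
\]

We claim that $V_0$ can be pulled back diffeomorphically along the orbit from $c_n$ to $c_{n-i+1}$. Suppose that it has been pulled back to $V_l\ni c_{n-l}$, with $l\le i-2$. Each half of $I_a$ is mapped onto the interval between $c_1$ and the fixed endpoint of $I_a$. So the next step is possible unless $c_1\in V_l$. In that case $l+1$ is matched and $c_{l+1}\in V_0$, contrary to the choice of $i$. This proves the claim.

Since $i$ is matched, $c_1$ is the endpoint of $V_{i-1}$ that is mapped to $c_i$. By (S2), $|(f_a^{i-1})'(c_{n-i+1})|\ge d_{i-1}/4$. As $n-i\ge m>N$, Lemma~\ref{growth} gives
\[
d_n\ge\tfrac14\,d_{n-i}\,d_{i-1}A_n\ge\tfrac1{10}\,d_{n-i}\,d_i\ge\frac{K_{n-i}\,d_i}{10\Lambda}.
\]
If $i\le N$, then $d_i\ge10\Lambda\phi_i$ by (C3), and so $d_n\ge K_n$. If $i>N$, then $d_i\ge K_i/\Lambda$, and \eqref{ratio} and (C3) give $d_n\ge K_nkN^2/(40\Lambda^2)\ge K_n$. Both cases contradict failure at time $n$.
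\end{proof}

The next inequality replaces the usual distortion estimate during binding.

\begin{lemma}\label{pole}
If $y\ne z$ and $yz>0$, then
\[
\frac1{|y-z|\,f'(y)^2}\le\frac1{|f'(z)|\,|f(y)-f(z)|}+\frac{3M}{2\,|f'(z)|\,f'(y)^2}.
\]
\end{lemma}

\begin{proof}
Let $B=|f'(y)|$ and $s=|f(y)-f(z)|/|y-z|$. The claim is equivalent to $|f'(z)|\le B^2/s+\frac32M|y-z|$. We have $s\le B+\frac12M|y-z|$, and hence $B^2/s\ge2B-s\ge B-\frac12M|y-z|$. It remains to note that $|f'(z)|\le B+M|y-z|$.
\end{proof}

For $N<s\le n$ put $Q(s)=(d_{s-1}/d_{n-1})^2$. Let $Q^*(s)=Q(s)$ for $s<n$, and let $Q^*(n)=10/9$. Put $\gamma_j=\frac32M$ if $\sigma_{m+j}=\sigma_j$, and $\gamma_j=M$ otherwise.

\begin{proposition}[Renewal inequality]\label{renewal}
\[
Q^*(m)\le\rho\sum_{j=J}^{p}\frac{\gamma_j}{d_j}\,Q^*(m+j).
\]
\end{proposition}

\begin{proof}
For $J\le j\le p$ let
\[
F_j=\frac{Q(m+j)}{d_{j-1}\,|c_{m+j}-c_j|}.
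\]
The denominator is nonzero, since $f_a^j$ is injective between $0$ and $c_m$. By (A3), $Q(m)\le\rho F_J$. For $j<p$ we have $Q(m+j)=Q(m+j+1)/f'(c_{m+j})^2$. So Lemma~\ref{pole}, with $y=c_{m+j}$ and $z=c_j$, gives
\[
F_j\le F_{j+1}+\frac{3M}{2d_j}\,Q(m+j).
\]
It remains to show that $F_p\le\gamma_pQ^*(m+p)/d_p$.

If $m+p<n$, or if $m+p=n$ and $\sigma_n\ne\sigma_p$, then $|c_{m+p}-c_p|\ge A_p/M$. Hence $F_p\le MQ(m+p)/d_p$. In the remaining case, Lemma~\ref{separation} gives $F_p\le\frac53M/d_p=\gamma_pQ^*(n)/d_p$.
\end{proof}

\section{Positive measure in parameter space}\label{s:measure}

\subsection{The counting argument}
A \emph{history} is a sequence $(\tau^0;j_1,\tau^1;\dots;j_q,\tau^q)$, with $q\ge0$, of nonempty words $\tau^l$ and integers $j_l$. It determines words $\sigma^0,\dots,\sigma^q$ as follows. The word $\sigma^0$ is $\sigma_1\dots\sigma_N\tau^0$. We require $J\le j_l\le|\sigma^{l-1}|$. The word $\sigma^l$ consists of $\sigma^{l-1}$, followed by the first $j_l-1$ letters of $\sigma^{l-1}$, followed by $\tau^l$.

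The \emph{weight} of the history is
\[
D_N^{-2}\,g(\tau^0)\prod_{l=1}^q\rho\,\gamma^{(l)}\,w_{j_l}(\sigma^{l-1})\,g(\tau^l).
\]
Here $\gamma^{(l)}=\frac32M$ if $\tau^l$ begins with the $j_l$-th letter of $\sigma^{l-1}$, and $\gamma^{(l)}=M$ otherwise. Let $u(\sigma)$ be the total weight of the histories whose last word is $\sigma$. It depends only on $\sigma$ and the constants, not on a parameter.

\begin{lemma}\label{pointwise}
If $a$ fails at time $n$, then $d_{n-1}^{-2}\le\frac{10}9\,u(\sigma_1\dots\sigma_n)$.
\end{lemma}

\begin{proof}
We have $d_{n-1}^{-2}\le D_N^{-2}Q^*(N+1)$. For $N<s\le n$ let $s'\le n$ be the first return with $s'\ge s$. By (A4)(a),
\[
Q^*(s)\le g(\sigma_s\dots\sigma_{s'})\,Q^*(s').
\]
Apply this inequality and Proposition~\ref{renewal} alternately, until every term contains $Q^*(n)=10/9$. At a return $m$ only indices $j\le p\le m$ occur, by Lemma~\ref{duration}. For these, $\sigma_{m+1}\dots\sigma_{m+j-1}=\sigma_1\dots\sigma_{j-1}$, and $1/d_j\le w_j(\sigma_1\dots\sigma_m)$ by Lemma~\ref{weights}. So the terms correspond to distinct histories with last word $\sigma_1\dots\sigma_n$, and each is at most $10/9$ times the weight of its history.
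\end{proof}

\begin{lemma}\label{total}
$\displaystyle\sum_\sigma K_{|\sigma|}\,u(\sigma)\le\frac{2\Gamma K_{N+1}}{(1-R)D_N^2}$.
\end{lemma}

\begin{proof}
By (A4)(d), the histories with $q=0$ contribute at most $2\Gamma K_{N+1}D_N^{-2}$. Consider a history with weight $v$ and last word $\sigma$ of length $m$. Extending it by $(j,\tau)$ gives a word of length $m+j+|\tau|-1$. We sum over $\tau$, separately for the two possible first letters, and then over $j$. By Lemma~\ref{weights}, the one-step extensions contribute at most
\[
v\rho\,\bigl(\tfrac32M+M\bigr)\,\Gamma\sum_{j=J}^mK_{m+j}\,w_j(\sigma)\le R\,K_mv .
\]
Summing the geometric series in $q$ gives the claim.
\end{proof}

\subsection{Metric estimates}
For a word $\sigma$ of length $n$, let $B_\sigma$ be the set of parameters which fail at time $n$ and whose first $n$ signs spell $\sigma$.

\begin{lemma}\label{diam}
$\operatorname{diam}B_\sigma\le\dfrac{10\,K_n\,u(\sigma)}{9LT}$.
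\end{lemma}

\begin{proof}
Let $a,b\in B_\sigma$ and $d=\min\{d_{n-1}(a),d_{n-1}(b)\}$. By \eqref{secant}, $1/|\bar d_j|\le\frac12(1/d_j(a)+1/d_j(b))$ for $j<n$. So (A2) and Lemma~\ref{growth} give $|\sum_{j<n}1/\bar d_j|\ge T_0-E_\infty=T$. Using \eqref{secant} again,
\[
|c_n(a)-c_n(b)|\ge Td\,|a-b| .
\]
On the other hand, $c_n(a)$ and $c_n(b)$ have the same sign. Each has modulus at most $K_n/(Ld)$, because $L|c_n|d_{n-1}\le d_n<K_n$. Hence $|a-b|\le K_n/(LTd^2)$, and Lemma~\ref{pointwise} applies.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{growth}, the sets $B_\sigma$ cover $\Omega\setminus\Omega^*$. By Lemmas~\ref{diam} and~\ref{total}, their diameters add up to at most $\eta$.
\end{proof}

\section{Completeness of the conditions}\label{s:complete}

Let $a_0$ be as in Theorem~\ref{t:local}, and put $M_1=\max\{2,\sup_I|f'|\}$. The letter $C$ denotes positive constants depending only on $f$ and $a_0$.

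Nowicki \cite{No} proved that for an S-unimodal Collet--Eckmann map the intervals of monotonicity of the iterates shrink exponentially. So there is $\chi>0$ such that
\begin{equation}\label{shrink}
d_i(a_0)\ge C^{-1}e^{\chi i},\qquad |V|\le Ce^{-\chi i}\ \text{ whenever $f_{a_0}^i$ is monotone on }V\subset I_{a_0}.
\end{equation}
By \eqref{typical}, for each fixed $C$,
\begin{equation}\label{slow}
\min\{|c_j(a_0)|:1\le j\le C\log t^{-1}\}\ge t^{o(1)}\qquad(t\to0).
\end{equation}
We take $\lambda=0$ and $k=G=1$. Then $\phi_i\le(1+i)^2$ for every $N$.

\subsection{Expansion outside the critical neighbourhood}

\begin{lemma}\label{outside}
For small $\delta$, and for all sufficiently short $\Omega\ni a_0$, the quantities in \eqref{sub} give $\Lambda\le\delta^{-C}$ and $\Gamma\le\delta^{-o(1)}$. These bounds are independent of $N$.
\end{lemma}

\begin{proof}
First let $\Omega=\{a_0\}$. Let $x$ be as in the definition of $H_i$, and let $V_\tau\subset I_{a_0}$ be the maximal interval of monotonicity of $f_{a_0}^i$ containing $x$. Let $r$ be the distance from $y=f_{a_0}^i(x)$ to the boundary of $f_{a_0}^i(V_\tau)$. By (S2), $|(f_{a_0}^i)'(x)|^{-1}\le|V_\tau|/r$.

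An endpoint of $f_{a_0}^i(V_\tau)$ in $\partial I_{a_0}$ is at a definite distance from $y\in X_{a_0}$. Any other endpoint is a point $c_j$, with $j\le i$, such that $f_{a_0}^j$ is monotone between $0$ and $f_{a_0}^{i-j}(x)$. This interval has length at least $\delta$, so $j\le C\log\delta^{-1}$ by \eqref{shrink}. If $|y|\le\delta$, then \eqref{slow} gives $r\ge\delta^{o(1)}$.

For general $y$ we use that $|f(v)-f(z)|\ge\frac L2|z|\,|v-z|$ when $vz\ge0$. This gives
\[
|y-c_j|\ge\frac L2\,\delta^2\prod_{l=1}^{j-1}\frac L2|c_l|\ge\frac L2\,\delta^2\Bigl(\frac L{2M}\Bigr)^{j-1}d_{j-1}\ge\delta^C .
\]
The intervals $V_\tau$ have disjoint interiors, so $\sum_\tau|V_\tau|^2\le Ce^{-\chi i}$. Hence, uniformly in $i$,
\[
H_i\le\delta^{-C}e^{-\chi i},\qquad H_i^0\le\delta^{-o(1)}e^{-\chi i}.
\]

Now choose $i_0$ with $H_{i_0}<e^{-\chi i_0/2}$. The suprema are taken over sets defined by closed conditions. By compactness, for short $\Omega\ni a_0$ this inequality persists, and the two bounds above persist for $i\le i_0$ up to a factor $2$. By \eqref{sub} they then hold for all $i$, with $\chi/2$ in place of $\chi$. Summing gives the lemma.
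\end{proof}

\subsection{Proof of Theorem~\ref{t:local}}
\emph{Choice of $\delta$.} Let $J=\lfloor\log\delta^{-1}/\log M_1\rfloor$. For $x\in\Delta$ and $1\le j\le J$ we have $|f_a^j(x)-c_j|\le M\delta$. On the other hand, $|c_j|\ge\delta^{o(1)}$ on a short enough $\Omega$, by \eqref{slow}. So $f_a^j(x)$ lies outside $\Delta$ and has sign $\sigma_j$. Moreover, between $c_1$ and $f_a(x)$ the quantity $|(f_a^{J-1})'|$ is within a factor $2$ of $d_{J-1}$. This gives (A3) with $\rho=4M/L^2$.

Put $D_j=d_j(a_0)/2$. By \eqref{shrink}, $\sum_{j\ge J}(1+j)^2/D_j\le\delta^{1/C}$. By \eqref{slow}, the least $j$ with $|c_j(a_0)|<3\delta$, if there is one, satisfies $j/\log\delta^{-1}\to\infty$ as $\delta\to0$. In view of Lemma~\ref{outside}, we can fix $\delta$ so small that $[-3\delta,3\delta]\subset X_a$ for $a$ near $a_0$, and
\begin{equation}\label{fix}
\tfrac52M\rho\,\Gamma\sum_{j\ge J}\frac{(1+j)^2}{D_j}<\frac14,\qquad
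D_j\ge10\Lambda(1+j)^2\ \text{ whenever }|c_j(a_0)|<3\delta .
\end{equation}

\emph{Choice of $N$.} Fix a small $\zeta>0$, and let $\eps=|\Omega|\to0$. Let $N$ be the first index with $d_N(a_0)\ge\eps^{\zeta-1}$. Then $N\to\infty$, $N\le C\log\eps^{-1}$, and $d_j(a_0)\le M_1\eps^{\zeta-1}$ for $j\le N$. By \eqref{slow}, for $j\le N$,
\begin{equation}\label{products}
\prod_{l=1}^jf'(\xi_l)=(1+o(1))\,(f_{a_0}^j)'(c_1)\qquad\text{whenever all }|\xi_l-c_l(a_0)|\le\eps^{\zeta/2}.
\end{equation}
We claim that
\begin{equation}\label{close}
|f_a^j(x)-c_j(a_0)|\le\eps^{\zeta/2}\qquad(a\in\Omega,\ x^2\le\eps,\ 1\le j\le N+1).
\end{equation}
Suppose that this holds up to $j\le N$. Let $\bar d_l$ be the products of difference quotients along the two orbits. The recursion behind \eqref{secant}, together with \eqref{products}, bounds the next difference by
\[
|\bar d_j|\,\eps\Bigl(M+\sum_{l\le j}\frac1{|\bar d_l|}\Bigr)\le C\eps\,d_j(a_0)\le C'\eps^\zeta .
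\]
The claim follows by induction.

By \eqref{products} and \eqref{close}, (A1) holds. So does (A2), with $T_0$ equal to half the modulus of the sum in \eqref{typical}. By \eqref{crude}, $\sup_mE_m\to0$. Together with \eqref{fix} this gives (C1)--(C3), with $T\ge T_0/2$ and $R\le1/2$. Thus $\eta=O(N^2\eps^{2-2\zeta})$, and $\eta\le\eps^{2-3\zeta}$ for small $\eps$.

\emph{The lower bound.} By \eqref{secant}, the interval $Y=c_{N+1}(\Omega)$ has length at least $C^{-1}\eps^\zeta$. It lies in $I_{a_0}$, by \eqref{close}. Put
\[
i=\lceil2\zeta\chi^{-1}\log\eps^{-1}\rceil,\qquad \eps'=\eps M_1^i\le\eps^{1-C\zeta}.
\]
Suppose that none of $c_{N+1},\dots,c_{N+i}$ vanishes on $\Omega$, so that their signs are constant. For $x=c_{N+1}(a)\in Y$ and $l<i$ we have $|f_{a_0}^l(x)-c_{N+1+l}(a)|\le\eps'$. So the points $x\in Y$ with $|f_{a_0}^l(x)|>\eps'$ for all $l<i$ lie in a single interval of monotonicity of $f_{a_0}^i$. By \eqref{shrink} they have measure at most $C\eps^{2\zeta}$.

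For $l<i$, the images of the maximal intervals of monotonicity of $f_{a_0}^l$ have their endpoints at distance at least $\eps^{o(1)}$ from $0$, by \eqref{slow}. By (S2), the remaining points of $Y$ therefore have measure at most $i\,\eps'\eps^{-o(1)}$. For small $\zeta$ the two bounds contradict $|Y|\ge C^{-1}\eps^\zeta$.

Hence $c_n(b)=0$ for some $b\in\Omega$ and some $n$ with $N<n\le N+i$. By \eqref{products} and \eqref{close}, Lemma~\ref{window} applies with $D=Cd_N(a_0)M_1^i$, which lies between $\eps^{\zeta-1}$ and $\eps^{-1-C\zeta}$. It gives an interval of regular parameters in $\Omega$ of length at least $\eps^{2+C\zeta}$. Since $\zeta$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{t:computable}}
Avila and Moreira \cite[Theorems A and B]{AM} proved that almost every non-regular quadratic map satisfies $\liminf n^{-1}\log d_n>0$ and $\limsup(-\log|c_n|)/\log n=1$. Levin \cite{Le} proved that, in the quadratic family, $\sum1/d_n<\infty$ implies that the sum in \eqref{typical} is nonzero. So Theorem~\ref{t:local} applies at almost every point of $\Omega^+\cap A$.

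Fix $\theta>0$. Consider the intervals $\omega\subset A$ with rational endpoints which satisfy the conditions with $\eta\le\theta|\omega|$. They form a Vitali cover of almost all of $\Omega^+\cap A$. So finitely many disjoint ones have total length at least $|\Omega^+\cap A|-\theta$. Letting $\theta\to0$ shows that the supremum is at least $|\Omega^+\cap A|$. The Main Theorem gives the reverse inequality.

In the proof of Theorem~\ref{t:local} all constants can be taken rational. There, (A4) was verified through \eqref{sub} from finitely many $H_i$ and $H_i^0$, and (C1) and (C2) were verified through \eqref{crude}. Such a verification consists of finitely many first-order statements about real numbers with rational coefficients, and these are decidable by Tarski's theorem. Enumerating all such verifications gives a computable sequence increasing to $|\Omega^+\cap A|$.

In the other direction, the parameters in $A$ with a hyperbolic attracting cycle of period at most $n$ form an explicit semialgebraic set. Its measure is computable uniformly in $n$, and increases to $|\Omega^-\cap A|$. By \cite{Ly2}, $|\Omega^-\cap A|=|A|-|\Omega^+\cap A|$. So we also have a computable sequence of upper bounds converging to $|\Omega^+\cap A|$. The algorithm generates both sequences and stops when they differ by less than $2^{-n}$. \qed

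\end{document}
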